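\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Vo}{V_{\mathrm{oval}}}
\newcommand{\Vb}{V_{\mathrm{bowl}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Ancient ovals and bowls for flames]{Ancient ovals and bowls for the parabolic Bernoulli problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study ancient solutions of the parabolic Bernoulli problem, a free boundary model for flame propagation. For the mean curvature flow, work of Angenent-Daskalopoulos-Sesum, Brendle-Choi and Choi-Haslhofer-Hershkovits-White shows that exactly three ancient solutions emerge from a round neck. We prove the corresponding theorem for flames in every dimension $n\geq 2$. Namely, we construct a translating bowl and a compactly supported ancient oval, and show that every ancient classical solution with bounded gradient that is asymptotic to the shrinking neck is the neck, the bowl or the oval. No concavity, monotonicity or symmetry is assumed. The main tool is a weighted stability estimate for the arrival time.
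\end{abstract}

\maketitle

\section{Introduction}

Recall that the parabolic Bernoulli problem asks for a function $u\geq 0$ such that
\begin{equation}\label{eq:B}
u_t=\Delta u\quad\text{in } \Omega_t:=\{u(\cdot,t)>0\}\subset\R^n,\qquad |\nabla u|=1\quad\text{on }\partial\Omega_t.
\end{equation}
It describes premixed flames in the limit of high activation energy, see Caffarelli-V\'azquez \cite{CV}. By a \emph{flame} we mean a classical solution with bounded spatial gradient: the sets $\Omega_t$ form a smooth family of smooth domains, and $u$ is smooth up to their boundary. A flame is \emph{ancient} if it is defined for all $t\ll 0$, and \emph{concave} if $\Omega_t$ is convex and $u(\cdot,t)$ is concave on it. The problem is invariant under rigid motions, time shifts and the dilations $u\mapsto \mu u(x/\mu,t/\mu^2)$.

Radial singularities were analyzed by Galaktionov-Hulshof-V\'azquez \cite{GHV}, and Petrosyan \cite{Pet} and Daskalopoulos-Lee \cite{DL} proved regularity up to extinction under convexity assumptions. Weiss \cite{We1,We2} found a monotonicity formula, and Andersson-Weiss \cite{AW} showed that flat free boundaries are regular. Recently, Liu-Munoz-Zhao \cite{LMZ} proved that Type I singularities are modelled on self-shrinkers, and classified the radial ones. They also point to degenerate neckpinches as a possible source of other singularities. For the mean curvature flow such neckpinches \cite{AV} are not described by their tangent flow alone, and one needs the following theorem.

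\begin{theorem}[{ancient mean curvature flows \cite{ADS1,ADS2,BC1,BC2,CHH,CHHW}}]\label{thm:mcf}
An ancient mean curvature flow in $\R^{n+1}$ whose tangent flow at $-\infty$ is $\R\times S^{n-1}$ is a shrinking cylinder, a translating bowl or an ancient oval. Each of these is unique up to space-time rigid motion and scaling.
\end{theorem}

Bamler-Lai \cite{BL} have since treated all cylinders, and Choi-Haslhofer \cite{CH} simplified part of the argument. For flames, curved travelling waves are known from the work of Hamel-Monneau \cite{HM}, but these are conical. To our knowledge, both the existence and the uniqueness part of Theorem \ref{thm:mcf} (ancient mean curvature flows) were open for flames in every dimension, even among concave and rotationally symmetric solutions.\\

We settle both parts here. Let $n\geq 2$ and write $x=(x_1,x')\in\R\times\R^{n-1}$. By \cite[Proposition 1.1]{CV} there is a unique radial self-shrinker $f$ supported on a ball $B'=\{|y'|<\varrho\}\subset\R^{n-1}$. The \emph{neck} is the flame
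\begin{equation}
U(x,t):=\sqrt{-t}\,f_+(x'/\sqrt{-t}).
\end{equation}
We call an ancient flame \emph{asymptotic to the neck} if, for $\tau\to-\infty$, the graph of the renormalized flame
\begin{equation}
\bar u(y,\tau):=e^{\tau/2}u(e^{-\tau/2}y,-e^{-\tau})
\end{equation}
over its support converges locally in the Hausdorff sense to the graph of $f$ over $\Sigma:=\R\times\overline{B'}$. Setting $h:=\frac12(f-y'\cdot\nabla f)>0$, we first have:

\begin{theorem}[existence]\label{thm:exist}
For every $n\geq2$ there are two concave, $\mathrm{O}_{n-1}$-symmetric ancient flames that are asymptotic to the neck and have the following properties.
\begin{enumerate}
\item Bowl: $\Vb$ is a travelling wave, namely $\Vb(x,t)=\Vb(x+te_1,0)$.
\item Oval: $\Vo$ is even in $x_1$ and has compact support at each time. For $\tau\to-\infty$, with the constant $\gamma>0$ from \eqref{eq:gamma}, it satisfies
\begin{equation*}
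\bar V_{\mathrm{oval}}(y,\tau)=f(y')-\frac{y_1^2-2}{4\gamma|\tau|}\,h(y')+o(|\tau|^{-1})\qquad\text{locally uniformly in }\R\times B'.
\end{equation*}
\end{enumerate}
\end{theorem}

Our main result says that there are no further examples:

\begin{theorem}[classification]\label{thm:main}
Up to rigid motion, time shift and dilation, every ancient flame that is asymptotic to the neck coincides on its interval of existence with $U$, $\Vb$ or $\Vo$.
\end{theorem}

In particular, the geometric properties of such flames need not be assumed:

\begin{corollary}[concavity and symmetry]
Every ancient flame that is asymptotic to the neck is concave, nonincreasing in time, and rotationally symmetric about a line.
\end{corollary}

We do not treat weak solutions, or cylinders with more than one Euclidean factor.\\

We now sketch the proofs. Several tools behind Theorem \ref{thm:mcf} (ancient mean curvature flows) are missing for flames. Rotational symmetry leaves two space variables, so neither the bowl nor the usual shrinker barriers can be obtained from an ODE. Moreover, the maximum principle for curvature quotients does not carry over, because of the free boundary terms, cf. \cite{LMZ}.

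Instead, we compare an arbitrary flame $u$ with a concave one $v$ through the time that $v$ needs to reach the graph of $u$. In Theorem \ref{thm:stab} (stability estimate) we show that a bound $\delta(1+|x|)^3$ for this time lag persists up to a constant factor, even where the curvature of $v$ is very large. A variable time shift of $v$ is not a barrier by itself. We therefore also keep a small paraboloid between the two graphs, which gains a term quadratic in the curvature. This is a version of the doubling of variables from \cite{CIL}. Since a cubic weight decays under renormalization, the difference of the two flames is controlled by a fixed compact part of the neck, and hence by finitely many Gaussian moments. A dichotomy in the spirit of Merle-Zaag \cite{MZ} then lets us match these moments with those of a neck, a bowl or an oval. The strategy of comparing with a best fitting model comes from \cite{CHH_tr,BL,CH}, and the construction of ovals from long ellipsoids goes back to White \cite{Wh1} and Haslhofer-Hershkovits \cite{HH}.

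\section{Local estimates}

Unless stated otherwise, constants $c>0$ and $C<\infty$ depend only on $n$. Let $\HH=\R^n\times[0,\infty)$ and
\begin{equation}
K^u_t:=\{X=(x,z)\in\HH\,:\,x\in\overline{\Omega_t},\ z\leq u(x,t)\}.
\end{equation}
Graphs are always taken over $\overline{\Omega_t}$, and interiors are relative to $\HH$.

From now on all flames satisfy $|\nabla u|\leq 1$. For concave flames this is seen by following the ray in direction $-\nabla u$ to the free boundary. For flames asymptotic to the neck, $(|\nabla u|-1)_+$ is a bounded continuous subsolution of the heat equation on $\R^n$ whose Gaussian averages tend to zero as $t\to-\infty$, so it vanishes. By \cite[Lemma 2.1]{LMZ} the gradient bound implies
\begin{equation}\label{eq:holder}
|u(x,t)-u(x,s)|\leq C|t-s|^{1/2}.
\end{equation}

We use three further standard facts. First, if $K^u_t$ is compact and lies in the interior of $K^v_t$, then this remains true at later times, by the strong maximum principle and the Hopf lemma. Second, a bound for $D^2u$ in a backward parabolic cylinder gives bounds for all derivatives, up to the free boundary, in a smaller one. Indeed, near each free boundary point the partial hodograph transform yields a uniformly parabolic equation with an oblique boundary condition, to which Schauder theory \cite{Lie} applies. Third, with $\rho=(4\pi)^{-n/2}e^{-|y|^2/4}$ we have Weiss' monotonicity formula \cite{We1,We2},
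\begin{equation}\label{eq:weiss}
W(\bar u):=\int_{\{\bar u>0\}}\Big(|\nabla\bar u|^2+1-\frac{\bar u^2}{2}\Big)\rho,\qquad \frac{d}{d\tau}W(\bar u)=-2\int_{\{\bar u>0\}}\bar u_\tau^2\,\rho .
\end{equation}

Throughout, we write $p=-\nabla u$, $A=-D^2u$ and $H=\tr A=-u_t$. On $\partial\Omega_t$ the vector $p$ is the outward unit normal $\nu$, and the boundary moves with velocity $-H\nu$.

\begin{lemma}[boundary identities]\label{lem:bdry}
On $\partial\Omega_t$ we have $A\nu=\lambda\nu$ for some function $\lambda$. Each of the functions $p_i$, $1+|p|^2$, $u+x\cdot p$ and $H$ satisfies $\partial_\nu g=\lambda g$. Moreover, for tangent vectors $e$ we have
\begin{equation}\label{eq:bdryA}
(\partial_\nu A)(e,e)=\lambda A(e,e)-|Ae|^2,\qquad (\partial_\nu A)(\nu,\nu)=|A|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $|p|^2=1$ tangentially gives $A\nu=\lambda\nu$, which implies the claim for the first three functions. Applying $\partial_t-H\partial_\nu$ to $|p|^2=1$ and using $p_t=\nabla H$ gives $\partial_\nu H=\lambda H$. Differentiating $Ap=\lambda p$ in direction $e$ gives the first identity in \eqref{eq:bdryA}. Subtracting its trace from $\partial_\nu H=\lambda H$ gives the second.
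\end{proof}

\begin{lemma}[persistence of holes]\label{lem:hole}
If $\overline{\Omega_{t_0}}$ is disjoint from $\overline B_R(x)$, then $x\notin\overline{\Omega_t}$ for $t_0\leq t\leq t_0+cR^2$.
\end{lemma}

\begin{proof}
Let $x=0$, $t_0=0$, $R=1$, and set $g=\frac1{40}\big(e^{10(|x|^2-1/2+Mt)}-1\big)$ with $M=2n+41$. On $\overline B_1$ we have $g_t>\Delta g$, and $|\nabla g|\leq\frac12$ where $g=0$. Also, $g>1$ on $\partial B_1$, and $g(0,t)<0$ for $t<1/(2M)$. For these times we claim that $u<g$ on $\overline{\Omega_t}\cap\overline B_1$. Up to a first contact the origin stays outside $\overline{\Omega_t}$, so $u\leq1$ on $\partial B_1$. Contact in $\Omega_t$ is excluded by $g_t>\Delta g$, and contact on $\partial\Omega_t$ by $|\nabla g|<1$.
\end{proof}

The following statement is close to \cite{AW}. For classical solutions it can be proved by White's method \cite{Wh2}.

\begin{proposition}[local regularity]\label{prop:reg}
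If the graphs of flames $u_j$, defined for $t\in[t_0,-1]$, converge to those of $U$ locally in the Hausdorff sense, uniformly in $t$, then they converge locally smoothly for $t\in(t_0,-1]$, including the free boundaries.
\end{proposition}

\begin{proof}
It suffices to bound $D^2u_j$ locally. Indeed, uniform convergence then forces the normal at every free boundary point to be close to the one of the neck, so there is a single sheet, and Schauder theory applies.

If there is no such bound, then point selection and rescaling give flames $\tilde u_j$ with $|D^2\tilde u_j|(x_j,0)=1$ and $|D^2\tilde u_j|\leq2$ on larger and larger backward cylinders. By interior estimates, and since the free boundary has bounded speed, there is a free boundary point at time $0$ within bounded distance of $x_j$. We take it as the origin.

Centered at a smooth free boundary point, $W$ tends to its half-space value $\frac12$ at small scales. At every fixed scale, the energy of $u_j$ converges to that of $U$ by dominated convergence. By monotonicity, the energy of $\tilde u_j$ thus converges to $\frac12$ at all scales. Hence, by \eqref{eq:holder} and \eqref{eq:weiss}, a subsequence converges locally uniformly to a self-similar function. Its Hessian on its positivity set is bounded and homogeneous of degree $-1$, so it vanishes. But by the Schauder estimates $\tilde u_j$ is caloric with $|D^2\tilde u_j|\geq\frac12$ on a cylinder of definite size near $(x_j,0)$, and this passes to the limit. This is a contradiction.
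\end{proof}

\section{Expansion at the neck}

In this section, we consider the renormalized equation
\begin{equation}
\bar u_\tau=L\bar u,\qquad\text{where}\quad L=\Delta-\tfrac12y\cdot\nabla+\tfrac12 .
\end{equation}
Let $d=n-1$ and $r=|y'|$. Solving $Lf=0$ by power series gives $f=f(0)-\sum_{i\geq1}c_ir^{2i}$ with all $c_i>0$. Hence $-f''>-f'/r>0$ for $r>0$, and $h=-\Delta f$ is positive on $\R^d$. Since $f(\varrho)=0$ and $f'(\varrho)=-1$, we get
\begin{equation}\label{eq:lambda}
\lambda_0:=-f''(\varrho)=\frac\varrho2-\frac{d-1}{\varrho}>\frac1\varrho,\qquad\text{so}\quad\varrho^2>2d.
\end{equation}
The functions $f_i=\partial_if$, $h$ and $k:=\Delta h=\frac12(h+rh')$ satisfy $Lf_i=\frac12f_i$, $Lh=h$ and $Lk=2k$. By Lemma \ref{lem:bdry} (boundary identities), $f_i$ and $h$ satisfy the Robin condition $\partial_\nu g=\lambda_0g$. We work with the operator $\mathcal L\phi:=h^{-1}L(h\phi)$ on $\Sigma$ with Neumann boundary condition. It is self-adjoint for the measure $dm=h^2\rho\,dy$, whose $L^2$-norm we denote by $\|\cdot\|$.

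The cross-sectional part of the next statement is known, see \cite[Section 4.2]{BHL} and \cite{LMZ}. The auxiliary function in the proof also appears in \cite{LMZ}.

\begin{proposition}[spectrum]\label{prop:spec}
The operator $\mathcal L$ has discrete spectrum. Its nonnegative eigenvalues are $1$, $\frac12$ and $0$, and the respective eigenspaces have the orthogonal bases
\begin{equation}\label{eq:basis}
1;\qquad y_1,\ f_i/h;\qquad \psi:=y_1^2-2,\ \ y_1f_i/h\qquad(i=2,\dots,n).
\end{equation}
\end{proposition}

\begin{proof}
We separate variables using Hermite polynomials in $y_1$ and spherical harmonics in $y'$. The radial parts of $h$ and $f_i$ do not change sign, so these functions are the first Robin eigenfunctions of $L$ on $B'$ in degrees $0$ and $1$. We must show that all other Robin eigenvalues are negative.

The top Dirichlet eigenvalue of $L$ on $B'$ is $0$, with eigenfunction $f$. If some degree had two nonnegative eigenvalues, then a combination of the eigenfunctions would vanish on $\partial B'$ and have nonnegative Rayleigh quotient. It would thus be a multiple of $f$, which violates the Robin condition. As the eigenvalues decrease with the degree, it remains to treat the first one in degree $2$, for $d\geq2$. The function $y_2f_3-2f_{23}$ lies in the kernel of $L$ and equals $-gy_2y_3/r^2$, where $g=-f-2df'/r$. Since $g(\varrho)>0$, domain monotonicity of the Dirichlet eigenvalue gives $g>0$ on $(0,\varrho]$. By \eqref{eq:lambda} we have $(g'-\lambda_0g)(\varrho)=1-2d/\varrho^2>0$, so Green's identity shows that this eigenvalue is negative.
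\end{proof}

Where $\bar u$ is smoothly close to $f$, we parametrize its graph over $\Sigma$ as
\begin{equation}\label{eq:graph}
(y_1,y')\mapsto\big(y_1,\sqrt{1+\phi}\,y',\sqrt{1+\phi}\,f(y')\big),
\end{equation}
which is possible since $h>0$. We call $\phi=\phi(y,\tau)$ the \emph{profile function}. To first order we have $\bar u=f+h\phi$ and, on the free boundary, $|\nabla\bar u|^2=1-2h\partial_\nu\phi$. Thus
\begin{equation}\label{eq:phi}
\phi_\tau=\mathcal L\phi+\mathcal N(y',\phi,D\phi,D^2\phi)\ \ \text{in }\Sigma,\qquad \partial_\nu\phi=\mathcal M(y',\phi,D\phi)\ \ \text{on }\partial\Sigma,
\end{equation}
where $\mathcal N$ and $\mathcal M$ are smooth and vanish to second order at $\phi=0$. They do not depend on $y_1$, because $y_1$ only enters through $\partial_\tau+\frac12y_1\partial_1$. Denote their quadratic parts by $\mathcal N_2$ and $\mathcal M_2$. Likewise, $W$ is the Gaussian integral of a smooth function of $(y',\phi,D\phi)$, and we denote its Taylor terms by $W_i$. Set
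\begin{equation}\label{eq:gamma}
\gamma:=\frac{\lambda_0}{2}\int_{\partial B'}h^2e^{-r^2/4}\Big/\int_{B'}h^2e^{-r^2/4}.
\end{equation}

\begin{proposition}[quadratic terms]\label{prop:quad}
We have
\begin{equation}\label{eq:quad}
\int_\Sigma\mathcal N_2(\psi)\psi\,dm+\int_{\partial\Sigma}\mathcal M_2(\psi)\psi\,h^2\rho=-4\gamma\|\psi\|^2 .
\end{equation}
Moreover, $W_1=0$, $W_2(\phi)=\int(|\nabla\phi|^2-\phi^2)\,dm$ and $W_3(\psi)=\frac83\gamma\|\psi\|^2$.
\end{proposition}

\begin{proof}
At $r=\varrho$ we have $h=\varrho/2$, $h'=\lambda_0h$ and $h''=(\frac12+\lambda_0^2)h$, and thus $k'-\lambda_0k=\frac12h(\lambda_0+h)$. Green's identity for $h$ and $k$ gives
\begin{equation}\label{eq:green}
\int_{B'}hk\,e^{-r^2/4}-\frac12\int_{\partial B'}h^3e^{-r^2/4}=\gamma\int_{B'}h^2e^{-r^2/4}.
\end{equation}
If $\phi=\phi(y_1)$, then $\bar u=F(y',1+\phi)$ with $F(y',S)=\sqrt Sf(y'/\sqrt S)$. Hence
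\begin{equation}\label{eq:slices}
L\bar u=F_S\,\mathcal L\phi+F_{SS}\,\phi_1^2,\qquad\text{and}\qquad|\nabla\bar u|^2=1+F_S^2\phi_1^2\ \ \text{on the free boundary}.
\end{equation}
At $S=1$ we have $F_S=h$ and $F_{SS}=-k$. So $\mathcal N_2(\phi)=-\frac kh\phi_1^2$ and $\mathcal M_2(\phi)=\frac h2\phi_1^2$. Since $\psi_1^2=4\psi+8$, equation \eqref{eq:quad} follows from \eqref{eq:green}.

Next, the first variation of $W$ in direction $\dot u$ is
\begin{equation*}
-2\int_{\{\bar u>0\}}\dot u\,L\bar u\,\rho+\int_{\partial\{\bar u>0\}}\frac{1-|\nabla\bar u|^2}{|\nabla\bar u|}\,\dot u\,\rho .
\end{equation*}
This gives $W_1$ and $W_2$. Along $\phi=s\psi$, by \eqref{eq:green} and \eqref{eq:slices}, the coefficient of $s^2$ in this expression is $8\gamma\|\psi\|^2$, which gives $W_3(\psi)$. Here the identities between Taylor terms extend from compactly supported to polynomial $\phi$ by approximation.
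\end{proof}

\section{Estimates for concave flames}

In this section, $v$ denotes a concave flame. Then $H/\sqrt n\leq|A|\leq H$, and $v$ is nonincreasing in time. If $v$ tends to zero at some time, we extend it by zero. We start with a local version of Tso's estimate \cite{Tso}.

\begin{proposition}[curvature estimate]\label{prop:curv}
If $v$ is defined for $t\in[-1,0]$ and $R^{-1}\leq v(0,0)\leq R$, then each derivative of $v$ is bounded on $B_R\times[-\frac12,0]$, up to the free boundary, in terms of $n$, $R$ and its order.
\end{proposition}

\begin{proof}
It suffices to bound $H$. In this proof constants may depend on $R$. Let
\begin{equation*}
G=v+x\cdot p-\frac{1+|p|^2}{4R},\qquad\zeta=(1+t)(4R^2-|x|^2).
\end{equation*}
By concavity $v+x\cdot p\geq v(0,t)\geq R^{-1}$. Using also \eqref{eq:holder}, on $B_{2R}\times[-1,0]$ we get $c\leq G\leq C$ and $|\nabla G|\leq CH$. Moreover, $(\partial_t-\Delta)G=-2H+|A|^2/(2R)$.

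Consider a positive maximum of $\zeta^2H/G$. On the free boundary we have $\partial_\nu(H/G)=0$ by Lemma \ref{lem:bdry} (boundary identities), and $\partial_\nu\zeta<0$ by convexity. So the maximum is interior. There $g=\log(H/G)$ satisfies $\nabla g=-2\nabla\zeta/\zeta$ and
\begin{equation*}
-\frac{C}{\zeta^{2}}\leq(\partial_t-\Delta)g=\nabla g\cdot(\nabla g+2\nabla\log G)+\frac{2H-|A|^2/(2R)}{G}\leq \frac{C}{\zeta^2}+\frac{CH}{\zeta}-cH^2 .
\end{equation*}
Hence $\zeta H\leq C$ at this point, and the assertion follows.
\end{proof}

In particular, locally bounded sequences of concave flames have locally uniformly convergent subsequences. After the initial time, and as long as the limit does not vanish, it is a concave flame and the convergence is smooth up to the free boundary. We use this without further mention.

\begin{lemma}[existence until extinction]\label{lem:long}
Let $w$ be smooth on $\overline B_1\subset\R^n$, with $D^2w>0$ and with $p\cdot Dw=w$ on $\partial B_1$. Then the positive part of $\min_{|p|\leq1}(w(p)-x\cdot p)$ is the initial value of a concave flame with compact support, which keeps the symmetries of $w$ and exists until it tends to zero at a finite time.
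\end{lemma}

\begin{proof}
The transform $w(p,t)=\max_{x\in\overline{\Omega_t}}(v(x,t)+x\cdot p)$ identifies compactly supported flames with $A>0$ with uniformly convex solutions of
\begin{equation*}
w_t=-\tr(D^2w)^{-1}\ \ \text{in }B_1,\qquad p\cdot Dw=w\ \ \text{on }\partial B_1 .
\end{equation*}
This oblique problem has a unique short time solution \cite{Lie}, which is smooth after the initial time. By Proposition \ref{prop:curv} (curvature estimate) we can continue it until $v$ tends to zero, provided $A$ stays positive definite. Suppose that $Ae=0$ with $e\neq0$ at a first time. Since $A(e,e)$ is caloric, this happens on the free boundary, where we may take $e$ tangential or normal. The Hopf lemma gives $(\partial_\nu A)(e,e)<0$, contradicting \eqref{eq:bdryA}. Finally, the extinction time is finite by comparison with a neck.
\end{proof}

Next, we rule out wide flat plateaus. The backward iteration is similar to Wang's argument for ancient flows in slabs \cite{Wang}.

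\begin{proposition}[nondegeneracy]\label{prop:nondeg}
Let $\kappa_0=f(0)/\varrho$. There is $\kappa=\kappa(n)\in(0,\kappa_0]$ with the following property. If $v$ has compact support and $v\geq\kappa_0\dist(\cdot,\R^n\setminus\Omega_t)$ holds at time $t_0$, then at all later times
\begin{equation}\label{eq:nondeg}
v\geq\kappa\dist(\cdot,\R^n\setminus\Omega_t).
\end{equation}
\end{proposition}

\begin{proof}
Fix $x$, let $R(t)=\dist(x,\R^n\setminus\Omega_t)$, and suppose that $v(x,t)<\kappa R$, where $R=R(t)$. If $t-2R^2<t_0$, then comparison with the Dirichlet heat flow in $B_R(x)$ gives $v(x,t)\geq c\kappa_0R$, which is absurd for small $\kappa$. Otherwise, for $s=t-R^2$ the Harnack inequality gives $v(x,s)\leq C_0v(x,t)$, with $C_0\geq1$. By concavity, $v\leq C\kappa R$ on $B_{4C_0R}(x)\times[s,t]$. Integrating
\begin{equation*}
\frac{d}{dt}\int v\zeta=\int v\Delta\zeta-\int_{\partial\Omega_t}\zeta
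\end{equation*}
for a cutoff function $\zeta$, we find a time in $[s,t]$ at which the free boundary has area at most $C\kappa R^{n-1}$ in $B_{2C_0R}(x)$. If $R(s)\leq C_0R$, then at this time the positivity set contains $B_R(x)$ and has a supporting hyperplane within distance $C_0R$ of $x$, so this area is at least $cR^{n-1}$. For small $\kappa$ we infer that $R(s)>C_0R$, and thus $v(x,s)<\kappa R(s)$. Repeating this step, we reach the first case after finitely many iterations.
\end{proof}

We call an ancient concave flame a \emph{model} if it satisfies \eqref{eq:nondeg}, the sets $K^v_t$ exhaust $\HH$, and it either exists for all times ($t_*=\infty$) or tends to zero at a time $t_*$. The neck is a model. The \emph{arrival time} of a model is $T(X):=\sup\{t:X\in K^v_t\}$.

\begin{theorem}[Hessian estimate for the arrival time]\label{thm:arrival}
The arrival time of a model belongs to $C^{1,1}(\HH)$, with $|D^2T|\leq C$. We have $DT=0$ on $\{T=t_*\}$. On $\{T<t_*\}$ it is smooth, and with $\mathbf e_i=(e_i,\partial_iv)$ we have
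\begin{equation}\label{eq:DT}
DT=\frac{(\nabla v,-1)}{H},\qquad D^2T(\mathbf e_i,\mathbf e_j)=-\frac{A_{ij}}H .
\end{equation}
\end{theorem}

\begin{proof}
Since $\partial_\nu H=\lambda H$, the strong maximum principle shows that a concave flame with $H=0$ at one point is static and affine up to that time. Thus models have $H>0$. For $x\in\overline{\Omega_t}$ let
\begin{equation*}
r(x,t)=\sup\{s>0\,:\,\max\nolimits_{\overline B_s(x)}v(\cdot,t)\geq s/2\}.
\end{equation*}
By Proposition \ref{prop:curv} (curvature estimate), $r$ is finite and $rH+r^2|\nabla H|+r^3|H_t|\leq C$.

We claim that $rH\geq c$. Otherwise, we normalize $r=1$ at the origin and pass to a limit with $H(0,0)=0$. At time $0$ the limit is a positive constant or a half-space solution whose support contains the origin. The first case contradicts \eqref{eq:nondeg}, and the second contradicts $\max_{\overline B_2}v\leq1$.

Thus $|\nabla H|\leq CH^2$ and $|H_t|\leq CH^3$. As $r$ is nonincreasing in $t$, the bound $-v_t\geq c/r$ also shows that $T$ is finite. The graphs of $v$ foliate $\{T<t_*\}\supset\{z>0\}$, and $T$ is continuous. Differentiating $T(x,v(x,t))=t$ gives \eqref{eq:DT}, and differentiating the formula for $DT$ gives $|D^2T|\leq C$. Finally, $r\to0$ locally uniformly as $t\to t_*<\infty$, so $DT=0$ on $\{T=t_*\}$.
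\end{proof}

\section{Stability estimate}

In this section, given a flame $u$ and a model $v$ with arrival time $T$, we consider the function
\begin{equation}
\mathcal D(t):=\sup\Big\{\frac{|T(X)-t|}{\langle x\rangle^{3}}\,:\,X\in K^u_t\,\triangle\,K^v_t\Big\}.
\end{equation}
Here $\langle x\rangle=(1+|x|^2)^{1/2}$, and we set $K^v_t=\{T\geq t\}$ for all $t\in\R$. We write $E(\tau)=E(u,v;\tau)$ for the value of $\mathcal D(-1)$ after the dilation that takes the time $-e^{-\tau}$ to $-1$. An ancient flame is an \emph{$\eps$-neck} if $E(u,U;\tau)\leq\eps$ for all $\tau\leq0$.

The arrival time of $U$ grows quadratically and our flames grow at most linearly. Hence $E(u,U;\tau)\to0$ is equivalent to local Hausdorff convergence of the renormalized graphs. For the same reason, $E(\cdot,U;\tau)$ is continuous under convergence of concave flames. By Proposition \ref{prop:reg} (local regularity), $\eps$-necks converge to $U$ locally smoothly as $\eps\to0$.

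\begin{theorem}[stability estimate]\label{thm:stab}
There are constants $\eps_0>0$ and $C<\infty$ with the following property. Let $v$ be a model that is an $\eps_0$-neck, and let $u$ be a flame on $[-1,t_1]$, where $t_1\leq1$. If $\mathcal D(-1)\leq1$, then $\mathcal D(t_1)\leq C\mathcal D(-1)$.
\end{theorem}

\begin{proof}
We will choose $\Lambda$ large, then $\eta$ small, and then $\eps_0$ small. The constants $c,C$ in this proof do not depend on these choices. Fix $\delta>\mathcal D(-1)/\eta$, write $X^\perp=(x',z)$, and set
\begin{equation}
r=(\eta^{-2}+|x|^2)^{1/2},\qquad\Phi=\delta(r^3-6r^2z),\qquad\ell=\Lambda\delta r^2 .
\end{equation}

\emph{Step 1: Rough bounds.} Given $X$, at times comparable to $-\eta^2r^2\leq-1$ the model is smoothly close to the neck over $B_{2r}$, at scale $\eta r$. Together with Theorem \ref{thm:arrival} (Hessian estimate for the arrival time) this gives
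\begin{gather}
|T(X)|^{1/2}+|DT(X)|\leq C(|X^\perp|+\eta r),\label{eq:rough}\\
T(X)\geq-3\eta^2r^2\ \Longrightarrow\ |X^\perp|\leq C\eta r.\label{eq:cone}
\end{gather}
Points of $K^u_{-1}$ with $\delta r\leq2\eta$ have $T\geq-1-\eta\delta r^3$, so \eqref{eq:cone} applies to them. By Lemma \ref{lem:hole} (persistence of holes) we get $|x'|\leq C\eta r$ on $\overline{\Omega^u_t}\cap\{\delta r\leq\frac32\eta\}$ for all $t\in[-1,t_1]$, and the gradient bound then controls the height. Hence there is $C_1=C_1(n)$ such that $|X^\perp|<C_1\eta r$ on $(K^u_t\cup K^v_t)\cap\{\delta r\leq\eta\}$ for these times.

Consider the compact set $\mathcal R=\{X\in\HH:\delta r\leq\eta,\ |X^\perp|\leq C_1\eta r\}$, and for $X\in\mathcal R$ the cap
\begin{equation*}
\mathcal C_X=X+\ell(x)\big\{(q,s)\,:\,0\leq s\leq\tfrac12(1-|q|^2)\big\}.
\end{equation*}
Note that $\ell\leq\Lambda\eta r$. For $\eta\ll\Lambda^{-2}$, on a neighborhood of $\mathcal C_X$ and with $r=r(x)$, we thus have
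\begin{equation}\label{eq:capbounds}
\begin{gathered}
|DT|\leq C\Lambda\eta r,\qquad|T-T(X)|\leq\tfrac14\delta r^3,\qquad|\Phi-\delta r^3|\leq\tfrac14\delta r^3,\\
5\delta r^2\leq-\Phi_z\leq7\delta r^2,\qquad 2|D_x\Phi|\leq-\Phi_z,\qquad|D^2\Phi|\leq C\delta r.
\end{gathered}
\end{equation}

\emph{Step 2: The barriers.} We claim that for all $X\in\mathcal R$ and $t\in[-1,t_1]$ we have
\begin{align}
X\in K^u_t\ &\Longrightarrow\ T+\Phi>t\ \text{ on }\mathcal C_X,\tag{$+$}\\
(T-\Phi)(X)\geq t\ &\Longrightarrow\ \mathcal C_X\subset\operatorname{int}K^u_t.\tag{$-$}
\end{align}
This gives $|T-t|\leq\frac54\delta r^3$ on $(K^u_t\triangle K^v_t)\cap\{\delta r\leq\eta\}$. On the rest of $K^u_t\cup K^v_t$ we have $z\leq Cr$, by $\mathcal D(-1)\leq1$, \eqref{eq:holder} and the gradient bound. There \eqref{eq:rough} gives $|T-t|\leq Cr^2\leq C\delta r^3/\eta$. So the claim implies the theorem.

By \eqref{eq:capbounds} and the choice of $\delta$, both implications hold for $t=-1$. They also hold if $\delta r=\eta$, since then $|T(X)|+|t|\leq C\eta\delta r^3$. Suppose one of them fails at a first time $t_0$, for some $X=(x,z)$ and $Y\in\mathcal C_X$. Then $X$ is an interior point of $\mathcal R$, and at time $t_0$ the implications still hold in their non-strict form. Let $\xi=x+\ell q$ be the horizontal component of $Y$. Put $X_*=Y$ in case $(+)$ and $X_*=X$ in case $(-)$. Then $(T\pm\Phi)(X_*)=t_0$, since in case $(-)$ we could otherwise move $X$ upwards.

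\emph{Step 3: At $X_*$ the model is smooth, with $H\ell\leq C$.} In case $(+)$, by \eqref{eq:capbounds} we have $T\geq T(Y)-C\ell^2/\Lambda$ on $\mathcal C_X$. Applying this to the top of the cap and using \eqref{eq:holder}, we get $v(x,T(Y))\geq\ell/4$ for large $\Lambda$. The claim now follows from Proposition \ref{prop:curv} (curvature estimate).

In case $(-)$, the upper boundary of $\mathcal C_X$ touches the graph of $u$ from below at $Y$. The gradients agree there, even if $|q|=1$, because $|\nabla u|\leq1$. Thus $u_t=\Delta u\geq-n/\ell$ at $(\xi,t_0)$. Given $\mu>|D(T-\Phi)(X)|$ and small $s>0$, we apply $(-)$ to $X+(0,s)$ at time $t_0-\mu s$. This gives $u(\xi,t_0-\mu s)>u(\xi,t_0)+s$, and hence $\mu\geq\ell/n$. Since $|D\Phi|\leq C\ell/\Lambda$, we infer that $|DT(X)|\geq\ell/(2n)$. The claim follows from Theorem \ref{thm:arrival} (Hessian estimate for the arrival time).

\emph{Step 4: The contact is interior.} Let $A$ and $H$ refer to the model at $X_*$, and set $\sigma=H\ell/\Lambda\leq C/\Lambda$. Since $H^{-1}\leq C\Lambda\eta r$, we have
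\begin{equation}\label{eq:small}
|\nabla\ell|+|D^2\Phi|\leq C\Lambda^2\eta\,\sigma\leq\sigma/4 .
\end{equation}
Near $X_*$ the level sets $\{T\pm\Phi=t\}$ are the graphs of a smooth function $w(\cdot,t)$. At $X_*$, using \eqref{eq:DT}, $|D^2T|\leq C$ and $H|D\Phi|\leq C\sigma$, we obtain
\begin{equation}\label{eq:w}
\nabla w=\nabla v+O(\sigma),\qquad w_t=-H+O(\sigma H),\qquad A_w:=-D^2w=A+O(\sigma H).
\end{equation}
Moreover, with $\theta=-H\Phi_z\in[5\sigma,7\sigma]$ we have
\begin{equation}\label{eq:slope}
\begin{aligned}
|\nabla w|&\leq\frac{1+\theta/2}{1+\theta}\leq1-\sigma&&\text{in case }(+),\\
|\nabla w|&\geq\frac{1-\theta/2}{1-\theta}\geq1+\sigma&&\text{in case $(-)$, if }z=0 .
\end{aligned}
\end{equation}
Let $(u^-,u^+)=(u,w)$ in case $(+)$ and $(u^-,u^+)=(w,u)$ in case $(-)$. Then $X$ lies on the graph of $u^-$ and $Y$ on the upper boundary of the cap, since otherwise we could move them upwards. Hence the function
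\begin{equation*}
Z(x,q,t)=u^+(x+\ell(x)q,t)-u^-(x,t)-\tfrac12\ell(x)(1-|q|^2),
\end{equation*}
defined for $x$ in the support of $u^-$, $|q|\leq1$ and $t\leq t_0$, has a local minimum $0$ at the contact point.

Minimality in $q$ and $|\nabla u^+|\leq1$ give $\nabla u^+=-q$. If $z=0$, then differentiating in $x$ in the inward direction $\nabla u^-$ gives $|\nabla u^-|\leq|\nabla u^+|+2|\nabla\ell|$. In both cases this contradicts \eqref{eq:small} and \eqref{eq:slope}. So $u^-$ and $u^+$ are positive at the contact point, the spatial differential of $Z$ vanishes, and $Z_t\leq0$. At most the one constraint $|q|\leq1$ is active. Hence the spatial Hessian of $Z$ is nonnegative on a half-space of directions, and thus in all directions.

\emph{Step 5: The contradiction.} Let $J=I+q\otimes\nabla\ell$. Writing the Hessian in the variables $(x,\xi)$, and using that $\ell$ is convex, for all vectors $\dot x,\dot\xi$ we get
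\begin{equation*}
D^2u^+(\dot\xi,\dot\xi)-D^2u^-(\dot x,\dot x)+\ell^{-1}|\dot\xi-J\dot x|^2\geq0 .
\end{equation*}
In case $(+)$ we take $\dot x=e_i$ and $\dot\xi=Je_i+c\ell A_we_i$. In case $(-)$ we take $\dot\xi=e_i$ and $J\dot x=e_i-c\ell A_we_i$. In this way $D^2u$ only enters through its trace when we sum over $i$, and we obtain
\begin{equation*}
\Delta u^+-\Delta u^-\geq\big(2c-c^2-Cc^2H\ell\big)\ell|A_w|^2-C|\nabla\ell|H .
\end{equation*}
By Step 3 we can fix $c=c(n)$ such that the bracket is at least $c$. Since $\ell H^2=\Lambda\sigma H$, we conclude from \eqref{eq:small} and \eqref{eq:w} that
\begin{equation*}
0\geq Z_t\geq\Delta u^+-\Delta u^--C\sigma H\geq\Big(\frac{c\Lambda}{2n}-C\Big)\sigma H .
\end{equation*}
For large $\Lambda$ this is impossible, which proves the theorem.
\end{proof}

If both $u$ and the model $v$ are $\eps$-necks, then by \eqref{eq:rough} we have $\sup_{\tau\leq0}E(\tau)\to0$ as $\eps\to0$. Let $E_{\mathrm{in}}$ be defined like $E$, but using only points with $|x|\leq R_0$.

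\begin{corollary}[control by the inner region]\label{cor:inner}
There is $R_0=R_0(n)$ such that, if $u$ and the model $v$ are $\eps$-necks with $\eps$ small, then for all $\tau\leq0$ we have
\begin{equation}
E(\tau)\leq\sup_{\tau'\leq\tau}e^{(\tau'-\tau)/4}E_{\mathrm{in}}(\tau').
\end{equation}
\end{corollary}

\begin{proof}
We dilate the time $\tau-2\log R_0$ to $t=-1$ and apply Theorem \ref{thm:stab} (stability estimate) with $t_1=-R_0^{-2}$. For $|x|\geq1$ we have $R_0^2\langle x\rangle^3\leq CR_0^{-1}\langle R_0x\rangle^3$. For large $R_0$ this gives
\begin{equation*}
E(\tau)\leq\max\big\{E_{\mathrm{in}}(\tau),\,R_0^{-1/2}E(\tau-2\log R_0)\big\}.
\end{equation*}
Since $E$ is bounded, the assertion follows by iteration.
\end{proof}

\section{Fast and slow convergence}

Fix a radial cutoff function $\chi(y')\geq0$ that equals $1$ near $\overline{B'}$. In this section, for the functions $e$ from \eqref{eq:basis}, we consider the moments
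\begin{equation}
P_e(u,\tau):=\|e\|^{-2}\int_{\R^n}(\bar u-f_+)\,\chi h e\,\rho .
\end{equation}
We group them as $P=(P_+,a,P_{\mathrm{rot}})$, where $P_+$ belongs to the positive eigenvalues and $a=P_\psi$. We denote the $y_1$-component of $P_+$ by $b$. If $v$ is a model, then for $R\geq1$ we have
\begin{equation}\label{eq:L1}
\int_{B_R}|\bar u-\bar v|(\cdot,\tau)\leq CR^{n+2}E(\tau).
\end{equation}
Indeed, for $\tau=0$ both functions lie between $v(\cdot,-1\pm\langle R\rangle^3E)$ on $B_R$, and $\int_{B_R}|v_t|\leq CR^{n-1}$ by the divergence theorem on the convex set $\Omega_t\cap B_R$.

Fix $\beta_0\in(0,\frac14]$ such that $\mathcal L$ has no eigenvalue in $[-\beta_0,0)$.

\begin{proposition}[linearization]\label{prop:lin}
Let $\beta\in\{\beta_0,-\frac14\}$. Suppose that the flames $u_j$ and the models $v_j$ are $\eps_j$-necks with $\eps_j\to0$, and that $N_j:=\sup_{\tau\leq0}e^{\beta\tau}E(u_j,v_j;\tau)\in(0,\infty)$. Then, along a subsequence, their profile functions satisfy
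\begin{equation}
(\phi_j-\hat\phi_j)/N_j\to\varphi\neq0\qquad\text{locally smoothly on }\Sigma\times(-\infty,0].
\end{equation}
The limit solves $\varphi_\tau=\mathcal L\varphi$ and is a combination of the functions \eqref{eq:basis} with eigenvalue larger than $-\beta$. Moreover, $(\bar u_j-\bar v_j)/N_j\to h\varphi1_\Sigma$ in $L^1_{\mathrm{loc}}$, and $(P(u_j,\tau)-P(v_j,\tau))/N_j$ converges to the coefficients of $\varphi(\cdot,\tau)$, both locally uniformly in $\tau$.
\end{proposition}

\begin{proof}
The arrival time of $U$ at the point \eqref{eq:graph} equals $-1-\phi$. Near compact parts of the graph, the rescaled arrival time of $v_j$ is $C^1$-close to it, by \eqref{eq:DT} and $|D^2T|\leq C$. For large $j$, uniformly in $\tau\leq 0$, this gives $|\phi_j-\hat\phi_j|\leq C\langle y\rangle^3E$ on any given compact set, as well as $E_{\mathrm{in}}\leq C\sup_{|y_1|\leq R_0}|\phi_j-\hat\phi_j|$.

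By \eqref{eq:phi}, the difference solves a linear oblique problem whose coefficients converge locally smoothly to those of the Neumann problem for $\partial_\tau-\mathcal L$. Schauder estimates thus give a limit $\varphi$ with $|\varphi|\leq Ce^{-\beta\tau}\langle y\rangle^3$, whose derivatives also grow polynomially in $y$. Its component with eigenvalue $\mu$ is proportional to $e^{\mu\tau}$, so it vanishes if $\mu<-\beta$. The $L^1$-convergence follows, and \eqref{eq:L1} controls the tails of the moments.

It remains to show that $\varphi\neq0$. By Corollary \ref{cor:inner} (control by the inner region) there are $\tau_j\leq0$ with $e^{\beta\tau_j}E_{\mathrm{in}}(\tau_j)\geq N_j/2$. If $\tau_j\to-\infty$, then shifting $\tau_j$ to $0$ we obtain in the same way a nonzero solution bounded by $Ce^{-\beta\tau}\langle y\rangle^3$ for all $\tau\in\R$. This is impossible, as $-\beta$ is not an eigenvalue. So $\tau_j$ is bounded, and $\varphi\neq0$.
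\end{proof}

We call a flame \emph{fast} if it is asymptotic to the neck and $\phi=O(e^{\tau/4})$ on every compact set. This property is invariant under translations, time shifts and dilations.

\begin{corollary}[determination by moments]\label{cor:det}
If $u$ and the model $v$ are $\eps$-necks with $\eps$ small, then
\begin{equation}\label{eq:det}
\sup_{\tau\leq0}e^{\beta_0\tau}E(u,v;\tau)\leq C|P(u,0)-P(v,0)| .
\end{equation}
Moreover, $u=v$ on the whole interval of existence of $u$, provided that either $P(u,0)=P(v,0)$, or both flames are fast and $P_+(u,0)=P_+(v,0)$.
\end{corollary}

\begin{proof}
Inequality \eqref{eq:det} follows by contradiction from Proposition \ref{prop:lin} (linearization) with $\beta=\beta_0$. For fast flames $\sup_{\tau\leq0}e^{-\tau/4}E$ is finite by Corollary \ref{cor:inner} (control by the inner region), and we argue in the same way with $\beta=-\frac14$. Under either matching condition we get $u=v$ for $t\leq-1$. After a dilation, any later time lies in $[-1,1]$, so Theorem \ref{thm:stab} (stability estimate) gives equality at that time as well.
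\end{proof}

\begin{lemma}[evolution of the neutral mode]\label{lem:neutral}
In Proposition \ref{prop:lin} (linearization), suppose that $v_j=U$, $\beta=\beta_0$ and $\varphi=a_\infty\psi$. Then
\begin{equation}
\big(a(u_j,0)-a(u_j,-1)\big)/N_j^2\to-4\gamma a_\infty^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $R_j=N_j^{-1/6}$. Since $N_jR_j^3\to0$, the translates of $u_j$ along the axis by any distances $O(R_j)$ converge to $U$ for $\tau\in[-3,0]$. The convergence is smooth for $\tau\in[-2,0]$ by Proposition \ref{prop:reg} (local regularity). Schauder estimates for \eqref{eq:phi}, in coordinates that move with the drift $\frac12y_1\partial_1$, thus give
\begin{equation}\label{eq:far}
|\phi_j|+|D\phi_j|+|D^2\phi_j|\leq CN_j\langle y_1\rangle^3\qquad\text{for }|y_1|\leq2R_j,\ \tau\in[-1,0].
\end{equation}
Let $\alpha_j(\tau)=\|\psi\|^{-2}\int\phi_j\psi\,\zeta(y_1/R_j)\,dm$, where $\zeta$ is a cutoff function supported in $[-2,2]$. We differentiate in $\tau$, insert \eqref{eq:phi} and integrate by parts, using $\mathcal L\psi=0$. The cutoff errors are smaller than any power of $N_j$. By \eqref{eq:far}, dominated convergence and \eqref{eq:quad} we get $\alpha_j'/N_j^2\to-4\gamma a_\infty^2$ uniformly on $[-1,0]$.

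Finally, we write the moment $a$ as a signed integral over the region between the two graphs, in the coordinates \eqref{eq:graph}. Up to negligible tails, it is then the Gaussian integral over $\Sigma$ of a smooth function of $y$ and $\phi_j$, whose linear part is $\alpha_j$. So $(a-\alpha_j)/N_j^2$ converges to a quadratic expression in $\varphi$. Since $\varphi$ does not depend on $\tau$, the assertion follows.
\end{proof}

\begin{corollary}[rigidity of the neck]\label{cor:rigid}
For small $\eps$, the only self-similar $\mathrm O_{n-1}$-symmetric $\eps$-neck is $U$. Moreover, every $\mathrm O_{n-1}$-symmetric model that is an $\eps$-neck is asymptotic to the neck.
\end{corollary}

\begin{proof}
For a sequence of counterexamples to the first claim, the limit $\varphi\neq0$ is static and symmetric, so $\varphi=a_\infty\psi$. Lemma \ref{lem:neutral} (evolution of the neutral mode) gives $a_\infty=0$, a contradiction. The second claim follows, since all blowdowns are self-similar by \eqref{eq:weiss}.
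\end{proof}

For $\omega\in\R^{n-1}$ let $u^\omega$ be the composition of $u$ with the rotation generated by $x\mapsto(-\omega\cdot x',x_1\omega)$. Suppose that $u$ is asymptotic to the neck. Moving the rotation to the test functions, we see that the maps $\omega\mapsto P(u^\omega,\tau)$ are smooth and converge in $C^2$ to the corresponding map for $U$. For $U$, the differential of $P_{\mathrm{rot}}$ at $\omega=0$ is the identity, and that of $a$ vanishes. Hence, for $\tau\ll0$ there is a unique small $\omega(\tau)$ such that
\begin{equation}
P^*(\tau):=P(u^{\omega(\tau)},\tau)=(P_+^*(\tau),a^*(\tau),0).
\end{equation}
We have $\omega(\tau)\to0$. If $u$ is $\mathrm O_{n-1}$-symmetric, then $\omega(\tau)=0$.

\begin{theorem}[dichotomy]\label{thm:dich}
A flame that is asymptotic to the neck is either fast, or \emph{slow} in the sense that
\begin{equation}\label{eq:slow}
a^*(\tau)=\frac{1+o(1)}{4\gamma\tau}\quad\text{and}\quad P^*_+(\tau)=o(|\tau|^{-1})\qquad\text{for }\tau\to-\infty.
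\end{equation}
\end{theorem}

\begin{proof}
We may assume $u\neq U$, so that $P^*(\tau)\neq0$ for $\tau\ll0$ by Corollary \ref{cor:det} (determination by moments). Given $\tau_j\to-\infty$, let $u_j$ be the dilation of $u^{\omega(\tau_j)}$ that takes $\tau_j$ to $0$. We apply Proposition \ref{prop:lin} (linearization) with $v_j=U$ and $\beta=\beta_0$. By \eqref{eq:L1} and \eqref{eq:det}, $N_j$ is comparable to $|P^*(\tau_j)|$. The limit has no rotational component, so $\omega(\tau_j-s)-\omega(\tau_j)=o(N_j)$. Uniformly for $s\in[0,1]$ this yields
\begin{equation}\label{eq:MZ}
|P_+^*(\tau-s)|\leq e^{-s/2}|P^*_+(\tau)|+o(|P^*(\tau)|),\qquad a^*(\tau-s)=a^*(\tau)+o(|P^*(\tau)|).
\end{equation}

If $|a^*|<|P_+^*|$ for all $\tau\ll0$, then $P^*(\tau)=O(e^{\tau/3})$. Summing increments, we also get $\omega(\tau)=O(e^{\tau/3})$. By \eqref{eq:det} the flame is fast.

Otherwise, $|P^*_+|\leq|a^*|$ at arbitrarily negative times, and iterating \eqref{eq:MZ} gives $P_+^*=o(a^*)$. Then every limit $\varphi$ is a nonzero multiple of $\psi$. A further rotation of $u_j$ of size $o(N_j)$ changes $a$ only by $o(N_j^2)$, since by \eqref{eq:L1} the derivative of $a$ with respect to the rotation is $O(N_j)$. Hence Lemma \ref{lem:neutral} (evolution of the neutral mode) yields $1/a^*(\tau)-1/a^*(\tau-1)\to4\gamma$. This proves \eqref{eq:slow}.
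\end{proof}

For $\vartheta=(\vartheta_0,\vartheta')\in\R\times\R^{n-1}$ we write $v^{[\vartheta]}(x,t)=v(x_1,x'+\vartheta',t-\vartheta_0)$.

\begin{corollary}[fast flames without linear mode]\label{cor:even}
A fast flame with $b(\tau)=0$ for all $\tau\ll0$ is a space-time translate of $U$.
\end{corollary}

\begin{proof}
The vector $P_+(U^{[\vartheta]},0)$ has $b=0$, and its other components equal $\vartheta+o(|\vartheta|)$. So for $\tau\ll0$ it agrees with $P_+(u,\tau)$ for some small $\vartheta$. Now apply Corollary \ref{cor:det} (determination by moments) to a dilation of $u$.
\end{proof}

\section{Construction of the models}

In this section, we fix $\eps>0$ small enough for the above results. We consider the functions
\begin{equation}
w(p)=\max_{\xi\in\R^n,\,|\xi|\leq\varrho}\big(f(|\xi|)+\xi\cdot p\big),\qquad w_j(p)=\big(w(p)^2+j^2p_1^2\big)^{1/2}\qquad(|p|\leq1).
\end{equation}
Since $f(|\xi|)$ is uniformly concave, $w$ satisfies the assumptions of Lemma \ref{lem:long} (existence until extinction), and hence so does $w_j$. Let $v_j$ be the resulting flame, started at $t=-1$, and let $t_j$ be its extinction time. It is even in $x_1$ and $\mathrm O_{n-1}$-symmetric.

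\begin{lemma}[ellipsoidal flames]\label{lem:approx}
The flames $v_j$ satisfy \eqref{eq:nondeg}. We have $v_j\to U$ and $t_j\to0$. For large $j$, the energy of $v_j$ centered at $(0,t_j)$ is initially less than $W(f_+)$.
\end{lemma}

\begin{proof}
Let $x\in\Omega_{-1}$ have distance $R$ from the boundary. Then $x\cdot p+R\leq(\varrho^2+j^2p_1^2)^{1/2}$ for $|p|=1$, and thus for $|p|\leq1$ by linearity in $p'$. By the minimax theorem there are $\theta>0$ and $s$ with $\theta^2+s^2/j^2\leq1$ and $\theta\varrho-|x-se_1|\geq R$. Since $w_j\geq\theta w+sp_1$, we get $v_j(x,-1)\geq\theta f(|x-se_1|/\theta)\geq\kappa_0R$. So Proposition \ref{prop:nondeg} (nondegeneracy) applies.

The initial graph consists of the points $(\theta\xi+se_1,\theta f(|\xi|))$, where $\xi=Dw(p)$, $s=j^2p_1/w_j$ and $\theta^2=1-s^2/j^2$. Let $\alpha=j^{-2}$. For $|x_1|\leq2\sqrt j$ we have $\xi_1=O(\alpha|s|)$, so the initial profile function satisfies
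\begin{equation}\label{eq:init}
\phi=-\alpha x_1^2+O(\alpha^2\langle x_1\rangle^2)\qquad\text{in }C^1 .
\end{equation}
Any subsequential limit $v$ of $v_j$ thus starts from $U(\cdot,-1)$. If $v(\cdot,t)$ is nonzero and independent of $x_1$, then by \eqref{eq:holder} it stays positive on the whole axis for a short time, and by concavity it stays independent of $x_1$. So $v$ is a compactly supported flame in $\R^{n-1}$, and comparison with time shifts of the shrinking ball gives $v=U$. Since $v_j\leq U$ by comparison, we get $t_j\to0$.

After renormalizing about $(0,t_j)$, equation \eqref{eq:init} becomes $\phi=c_j-\alpha\psi+O(\alpha^2\langle y_1\rangle^2)$ with constants $c_j\to0$. The region $|y_1|\geq\sqrt j$ contributes $O(e^{-j/8})$ to the energy. Since $\psi$ lies in the kernel of $W_2$, Proposition \ref{prop:quad} (quadratic terms) gives
\begin{equation*}
W-W(f_+)=-c_j^2\|1\|^2-\tfrac83\gamma\alpha^3\|\psi\|^2+O\big(|c_j|^3+c_j^2\alpha+|c_j|\alpha^2+\alpha^4\big),
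\end{equation*}
which is negative for large $j$.
\end{proof}

\begin{theorem}[the oval]\label{thm:oval}
There is a slow model $\Vo$ with the properties stated in Theorem \ref{thm:exist} (existence).
\end{theorem}

\begin{proof}
Shift $t_j$ to $0$, and let $\tau_j$ be the first time at which $E(v_j,U;\tau)=\eps$. If there were no such time, then by \eqref{eq:weiss} and Corollary \ref{cor:rigid} (rigidity of the neck) the renormalized flame would converge to the neck as $\tau\to+\infty$. For large $j$ this contradicts the energy inequality in Lemma \ref{lem:approx} (ellipsoidal flames). So $\tau_j$ is finite, and by the same lemma $\tau_j\to\infty$.

We dilate $\tau_j$ to $0$ and pass to a limit $\Vo$. This is a model with the required symmetries, it is an $\eps$-neck, and $E(\Vo,U;0)=\eps$. By Corollary \ref{cor:rigid} (rigidity of the neck) it is asymptotic to the neck.

Suppose it is fast. By Corollary \ref{cor:even} (fast flames without linear mode) and symmetry, it equals $U(x,t-s)$ for some $s\neq0$. The approximating flames vanish for $t\geq0$, so $s<0$. Their slices are largest at $x_1=0$, so at a fixed early time they eventually lie strictly below $U(x,t-s/2)$. Then they vanish by time $s/2<0$, a contradiction.

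Hence $\Vo$ is slow. The asymptotic expansion follows from \eqref{eq:slow} and Proposition \ref{prop:lin} (linearization). Finally, if the support were unbounded at some time, then by convexity and symmetry it would contain a line at all earlier times. This line would be parallel to the axis. By concavity the flame would then be independent of $x_1$ at these times, contradicting \eqref{eq:slow}.
\end{proof}

\begin{proposition}[limit at the tip]\label{prop:tip}
There is a fast $\mathrm O_{n-1}$-symmetric model $V$ that is nonincreasing in $x_1$ and whose support does not contain a line at any time.
\end{proposition}

\begin{proof}
Let $T$ be the arrival time of the oval. For large $j$, we center the oval at the free boundary point $(je_1,T(je_1,0))$. The renormalized flame then tends to the neck as $\tau\to-\infty$ and to a half-space solution as $\tau\to+\infty$. So there is a first time $-2\log r_j$ at which $E(\cdot,U;\tau)=\eps$. We dilate this time to $0$ and pass to a limit $V$. As before, $V\neq U$ is a symmetric model that is asymptotic to the neck. By Theorem \ref{thm:arrival} (Hessian estimate for the arrival time) the arrival times converge, so that of $V$ vanishes at the origin. Hence $V$ is not a space-time translate of $U$.

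If $j/r_j$ stayed bounded along a subsequence, then, since $|T(je_1,0)|\leq Cj^2$, the limit would be a translate of the blowdown $U$ of the oval. Therefore $j/r_j\to\infty$, and so $V$ is nonincreasing in $x_1$. Thus its normalized profile function cannot converge to $-\psi$, and $V$ is fast by Theorem \ref{thm:dich} (dichotomy). If its support contained a line, then $V$ would be independent of $x_1$ at all earlier times, contradicting Corollary \ref{cor:even} (fast flames without linear mode).
\end{proof}

\section{Classification}

In this section, we match moments using the Poincar\'e-Miranda theorem: a continuous map from a box in $\R^N$ to $\R^N$ has a zero if, for each $i$, its $i$-th component has opposite signs on the two $i$-th faces.

\begin{theorem}[fast convergence]\label{thm:fast}
Up to space-time translation, dilation and reflection in $x_1$, every fast flame is $U$ or $V$. Moreover, a dilation $\Vb$ of $V$ satisfies $\Vb(x,t)=\Vb(x+te_1,0)$.
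\end{theorem}

\begin{proof}
Set $V_\mu(x,t)=|\mu|V(x_1/\mu,x'/|\mu|,t/\mu^2)$ for $\mu\neq0$, and $V_0=U$. We consider the continuous family $V_\mu^{[\vartheta]}$ on the box $\{|\vartheta|_\infty\leq\theta,\ |\mu|\leq\mu_0\}$, where $\mu_0\ll\theta\ll1$. Its members are fast models and $\eps$-necks. The components of $P_+(V_\mu^{[\vartheta]},0)$ other than $b$ differ from $\vartheta$ by at most $\theta/2$. By Proposition \ref{prop:tip} (limit at the tip) we have $b<0$ for $\mu=\mu_0$ and $b>0$ for $\mu=-\mu_0$. Hence these vectors cover a neighborhood of the origin. If $u$ is fast, this neighborhood contains $P_+(u,\tau)$ for $\tau\ll0$, and Corollary \ref{cor:det} (determination by moments) gives the first assertion.

We apply this to the translates of $V$. By monotonicity and symmetry, for every $s\in\R$ there are $\mu>0$ and $t_s$ such that $V(x+se_1,t)=V_\mu(x,t+t_s)$. If $\mu\neq1$, then $V$ is invariant under a nontrivial dilation about some space-time point. It then coincides with its blowdown about this point, which is a translate of $U$. This is impossible, so $\mu=1$. The arrival time of $V$ thus satisfies $T(X+se_1)=T(X)-t_s$. Hence $t_s$ is continuous and additive, so it is a multiple of $s$. The factor is positive, since $V$ is nonincreasing and nonconstant in $x_1$, and a dilation makes it equal to $1$.
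\end{proof}

\begin{theorem}[slow convergence]\label{thm:slow}
Up to rigid motion, time shift and dilation, every slow flame is $\Vo$.
\end{theorem}

\begin{proof}
Given a slow flame $u$ and $\tau_j\to-\infty$, let $u_j$ be the dilation of $u^{\omega(\tau_j)}$ that takes $\tau_j$ to $0$. Then $\alpha_j:=-a(u_j,0)$ is positive and tends to zero, and all other moments are $o(\alpha_j)$. By \eqref{eq:slow} for the oval and by continuity, there are compact intervals $I_j$, tending to $-\infty$, on which $\mu(\tau):=-a(\Vo,\tau)/\alpha_j$ takes values in $[\frac12,2]$, with the values $\frac12$ and $2$ at the endpoints.

For $\tau\in I_j$, $|s|\leq1$, $|\vartheta|_\infty\leq3$ and $|\omega|_\infty\leq1$ we define a model $v$ as follows. We dilate the oval such that $\tau$ becomes $0$, replace $x_1$ by $x_1+s$, and then apply the shift $\alpha_j\vartheta$ and the rotation $\alpha_j\omega$. For large $j$ all these models, as well as $u_j$, are $\eps$-necks. Proposition \ref{prop:lin} (linearization), applied to the oval up to time $\tau+1$, shows that
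\begin{equation*}
\frac{\bar v(\cdot,0)-f_+}{\alpha_j}=\big(-\mu h\,(\psi+2sy_1+s^2)+\vartheta_0h+\vartheta'\cdot\nabla f+y_1\,\omega\cdot\nabla f\big)1_\Sigma+o(1)
\end{equation*}
in $L^1_{\mathrm{loc}}$, uniformly in the parameters, with tails controlled by \eqref{eq:L1}. In the order of \eqref{eq:basis}, this yields
\begin{equation*}
\frac{P(v,0)-P(u_j,0)}{\alpha_j}=\big(\vartheta_0-\mu s^2,\ -2\mu s,\ \vartheta',\ 1-\mu,\ \omega\big)+o(1).
\end{equation*}
For large $j$ the Poincar\'e-Miranda theorem, in the variables $(\vartheta_0,s,\vartheta',\tau,\omega)$, gives parameters with $P(v,0)=P(u_j,0)$. Then $u_j=v$ by Corollary \ref{cor:det} (determination by moments).
\end{proof}

Theorem \ref{thm:oval} (the oval) and Theorem \ref{thm:fast} (fast convergence) establish Theorem \ref{thm:exist} (existence). Theorem \ref{thm:dich} (dichotomy), Theorem \ref{thm:fast} (fast convergence) and Theorem \ref{thm:slow} (slow convergence) together establish Theorem \ref{thm:main} (classification).

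\end{document}
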